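\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{rem}[teo]{Remark}
\def\R{\mathbb{R}}\def\C{\mathbb{C}}\def\Z{\mathbb{Z}}
\def\Om{\Omega}\def\Ga{\Gamma}\def\ph{\varphi}\def\ep{\varepsilon}
\def\pa{\partial}\def\dv{\operatorname{div}}
\def\cA{\mathcal{A}}\def\cB{\mathcal{B}}\def\cC{\mathcal{C}}
\def\cF{\mathcal{F}}\def\cG{\mathcal{G}}\def\cL{\mathcal{L}}
\def\cR{\mathcal{R}}\def\cY{\mathcal{Y}}

\title{\sc The strong competition limit of the time--dependent Gross--Pitaevskii system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For the time--dependent Gross--Pitaevskii system
\[
\begin{cases}
i\pa_t\psi_1+\Delta\psi_1+\omega_1|\psi_1|^2\psi_1=\beta|\psi_2|^2\psi_1\\
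i\pa_t\psi_2+\Delta\psi_2+\omega_2|\psi_2|^2\psi_2=\beta|\psi_1|^2\psi_2
\end{cases}
\]
in dimension $N\le3$, we identify the dynamics as $\beta\to+\infty$. Each wave function solves a scalar Schr\"odinger equation in a moving region and vanishes on the interface, which moves so that the two gradients have the same modulus. We prove that this free boundary problem has a unique smooth local solution for a class of data which is dense among the segregated states of finite energy. As long as this solution remains nondegenerate, the solutions of the system converge to it in the energy space, with an explicit rate. Vortices and slip along the interface are allowed, and no symmetry, smallness or stability is assumed. The proofs use symplectic changes of variables which preserve segregation.
\end{abstract}

\section{Introduction}

This paper determines the limit, as $\beta\to+\infty$, of the flow generated by the coupled Schr\"odinger equations
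\begin{equation}\label{GP}
\begin{cases}
i\pa_t\psi_1+\Delta\psi_1+\omega_1|\psi_1|^2\psi_1=\beta|\psi_2|^2\psi_1\\
i\pa_t\psi_2+\Delta\psi_2+\omega_2|\psi_2|^2\psi_2=\beta|\psi_1|^2\psi_2\\
\psi_1(t),\psi_2(t)\in H^1_0(\Om;\C).
\end{cases}
\end{equation}
Here $\omega_1,\omega_2\in\R$, $N\le3$, and $\Om$ is either a smooth bounded domain of $\R^N$ or the torus $(\R/2\pi\Z)^N$, in which case $\pa\Om=\emptyset$. The system governs a mixture of two Bose--Einstein condensates, and $\beta$ measures their mutual repulsion. For large $\beta$ the condensates occupy essentially disjoint regions, and one would like to know how these regions move.

For standing waves $(e^{i\lambda t}u,e^{i\mu t}v)$ the limit is well understood. Segregation of ground states goes back to \cite{ctv,clll}. Uniform convergence of general bounded families was proved in the plane in \cite{ww}. Noris, Tavares, Terracini and Verzini \cite{nttv} obtained uniform H\"older bounds, strong $H^1$ convergence and vanishing of the interaction energy, and Soave and Zilio \cite{sz} obtained uniform Lipschitz bounds. The regularity of the interface and the reflection law $|\nabla u|=|\nabla v|$ are studied in \cite{cl,tt,dwz2}, the transition layer of width $\beta^{-1/4}$ in \cite{blwz}, and solutions with a prescribed limit in \cite{cs,kpv}. Much of this theory extends to the parabolic flow \cite{dwz1,dwz2}. It rests on the maximum principle and on monotonicity formulae, which are not available for \eqref{GP}. Waves on the interface have been studied in physics (see for instance \cite{maz}), but to our knowledge there is no theorem describing the limit of \eqref{GP} with a moving interface, even for $N=1$.

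We show that the limit is the free boundary problem
\begin{equation}\label{FB}
\begin{cases}
i\pa_t\ph_j+\Delta\ph_j+\omega_j|\ph_j|^2\ph_j=0&\text{in }\Om_j(t),\quad j=1,2,\\
\ph_j=0&\text{on }\pa\Om_j(t),\\
|\nabla\ph_1|^2=|\nabla\ph_2|^2&\text{on }\Ga(t)=\pa\Om_1(t)\cap\pa\Om_2(t).
\end{cases}
\end{equation}
Thus $\Ga(t)$ is a massless hard wall on which the two quantum pressures balance. Its velocity $v$ along a unit normal $\nu$ is implicit in \eqref{FB}: differentiating the Dirichlet condition gives $\Delta\ph_j=iv\,\pa_\nu\ph_j$ on $\Ga(t)$.

\begin{defi}
Let $\Ga\subset\Om$ be a nonempty smooth compact hypersurface without boundary, such that $\Om\setminus\Ga$ is the disjoint union of two open sets $\Om_1,\Om_2$ with $\Ga=\pa\Om_1\cap\pa\Om_2$. A pair $\ph=(\ph_1,\ph_2)$ is a \emph{nondegenerate state} with interface $\Ga$ if
\begin{itemize}
\item[(a)] $\ph_j\in C^\infty(\overline\Om_j;\C)$, and $\ph_j=0$ in $\overline\Om\setminus\Om_j$;
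\item[(b)] $\nabla\ph_j\ne0$ on $\pa\Om_j$, and $\nabla\ph_j$ has real rank two at every zero of $\ph_j$ in $\Om_j$.
\end{itemize}
A family $\ph(t)$, $t\in[0,T]$, of such states is \emph{smooth} if the sets $\Om_j(t)$ move by a smooth isotopy and $\ph_j$ is smooth on $\bigcup_t\{t\}\times\overline\Om_j(t)$. A \emph{regular solution} is a smooth family of nondegenerate states which solves \eqref{FB}. A nondegenerate state is \emph{compatible} if it is the initial value of a smooth family satisfying \eqref{FB} to infinite order at $t=0$.
\end{defi}

Condition (b) allows point vortices if $N=2$ and vortex filaments if $N=3$. Compatibility is the usual necessary condition for a boundary value problem to have a smooth solution.

Every datum in $H^2\cap H^1_0$ gives rise to a maximal solution of \eqref{GP} in $C([0,T_\beta);H^2\cap H^1_0)\cap C^1([0,T_\beta);L^2)$, and solutions will be understood in this sense. We put
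\[
I_\beta(\psi)=\beta\int_\Om|\psi_1|^2|\psi_2|^2 .
\]
We can now state our results.

\begin{teo}\label{conv}
Let $\ph$ be a regular solution of \eqref{FB} on $[0,T]$. There exist $C,\ep_0>0$, independent of $\beta$, with the following property. If $\psi$ solves \eqref{GP} and
\[
\ep:=\|\psi(0)-\ph(0)\|_{H^1}+I_\beta(\psi(0))+\beta^{-1/4}\le\ep_0,
\]
then, for every $t\in[0,T]\cap[0,T_\beta)$,
\begin{equation}\label{main}
\|\psi(t)-\ph(t)\|_{L^2}^2+\|\psi(t)-\ph(t)\|_{H^1}^4+I_\beta(\psi(t))\le C\ep .
\end{equation}
Moreover $T_\beta>T$ if $N\le2$ or if $\Om$ is the torus.
\end{teo}

\begin{teo}\label{exist}
\begin{itemize}
\item[(i)] Every compatible state is the initial value of a regular solution of \eqref{FB} on some interval $[0,T]$, $T>0$.
\item[(ii)] Two regular solutions on $[0,T]$ with the same initial value coincide.
\item[(iii)] Compatible states are dense, for the $H^1$ norm, in
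\[
\{\ph\in H^1_0(\Om;\C^2):\ \ph_1\ph_2\equiv0,\ \ph_1\not\equiv0,\ \ph_2\not\equiv0\}.
\]
\end{itemize}
\end{teo}

Theorem \ref{conv} is the dynamical counterpart of the convergence in energy proved in \cite[Theorem 1.2]{nttv}. The data need not have the profile of the transition layer, and no uniform $L^\infty$ bound is required. Since $H^2\cap H^1_0$ is dense in $H^1_0$, there are always data with $\ep\le2\beta^{-1/4}$. In Theorem \ref{exist} the arguments of $\pa_\nu\ph_1$ and $\pa_\nu\ph_2$ may be unrelated (Lemma \ref{compat}). So the two superfluids may slide along $\Ga$, and the problem is still solvable in $C^\infty$, without surface tension or a sign condition.

We do not treat interfaces which meet $\pa\Om$, nor continuation past a degeneracy such as a reconnection, and we do not claim that the exponents in \eqref{main} are optimal. Some restriction on the data is unavoidable: for a general segregated datum of finite energy, the limit depends on the approximating sequence (Remark \ref{example}).

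In Section \ref{frames} we find a linear symplectic change of variables which preserves segregation and makes a given regular solution stationary. The transformed Hamiltonian serves as a modulated energy. The stationary state is a critical point of this Hamiltonian at every time, hence also of its time derivative, and both functionals are therefore quadratic in a suitable distance (Section \ref{convergence}). Similar changes of variables turn the linearization of \eqref{FB} into a Hamiltonian system with a fixed form domain, which leads to Theorem \ref{exist} (Section \ref{limit}).

Several ingredients come from other contexts. Modulated energies were used for singular limits in \cite{bre}, and the use of null Lagrangians to compare a diffuse interface with a sharp one is in the spirit of \cite{fls}. Unitary changes of variables are standard for walls with prescribed motion \cite{dj}. We also use the classical energy method for time--dependent forms \cite{kis}, Alinhac's good unknown \cite{ali}, and the Nash--Moser theorem in Hamilton's form \cite{ham}.

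\section{Symplectic frames}\label{frames}

We identify $\C$ with $\R^2$. A dot denotes the real scalar product of vectors or matrices, and $(\xi,\zeta)=\sum_j\int\xi_j\cdot\zeta_j$. When $j$ and $k$ label components, $\{j,k\}=\{1,2\}$. We fix a smooth function $\eta:\R\to[0,1]$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$.

A \emph{frame} consists of a smooth family of diffeomorphisms $\Phi_t$ of $\overline\Om$, equal to the identity for $t=0$ and near $\pa\Om$, and of two smooth maps $B_j(t,y)\in SL(2,\R)$. It acts on pairs of functions by
\[
(T_tz)_j\circ\Phi_t=J^{-1/2}B_jz_j,\qquad J=\det D\Phi_t .
\]
Since both components are moved by the same diffeomorphism, $T_t$ preserves segregation. Put $X=\pa_t\Phi_t\circ\Phi_t^{-1}$, $S_j=(\pa_tB_j\,B_j^{-1})\circ\Phi_t^{-1}$ and
\[
(\cG\xi)_j=-X\cdot\nabla\xi_j-\tfrac12(\dv X)\xi_j+S_j\xi_j .
\]
The matrices $S_j$ are trace--free. Conversely, by solving ordinary differential equations, any smooth $X$ vanishing near $\pa\Om$ and any smooth trace--free $S_1,S_2$ come from a frame with $T_0=\mathrm{id}$.

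\begin{lemma}\label{ident}
For every frame we have
\[
(iT_tz,T_t\zeta)=(iz,\zeta),\qquad \pa_t(T_tz)=\cG T_tz+T_t\pa_tz,
\]
and, pointwise,
\begin{equation}\label{sym}
i(\cG\xi)_j\cdot\zeta_j-i(\cG\zeta)_j\cdot\xi_j=-\dv\big((i\xi_j\cdot\zeta_j)X\big).
\end{equation}
\end{lemma}

\begin{proof}
The first identity follows from $ia\cdot b=\det(a,b)$, and the second from $\pa_tJ=J(\dv X)\circ\Phi_t$. The third follows from Leibniz' rule, because $iS$ is symmetric when $S$ is trace--free.
\end{proof}

\begin{prop}\label{freeze}
For every smooth family $\ph(t)$ of nondegenerate states there is a frame such that $\ph(t)=T_t\ph(0)$.
\end{prop}

\begin{proof}
It suffices to find a field $X$ whose flow carries $\Ga(0)$ to $\Ga(t)$, and trace--free matrices $S_j$, such that
\begin{equation}\label{transport}
R_j:=\pa_t\ph_j+X\cdot\nabla\ph_j+\tfrac12(\dv X)\ph_j=S_j\ph_j\quad\text{in }\Om_j(t).
\end{equation}
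Let $Z_j=\{(t,x):x\in\Om_j(t),\ \ph_j(t,x)=0\}$. The sets $Z_1$, $Z_2$, the space--time interface and $[0,T]\times\pa\Om$ are compact and disjoint, so we may prescribe $X$ near each of them separately. We take $X=0$ near $\pa\Om$, and near the interface we take any extension of its velocity. Near $Z_j$ the matrix $\nabla\ph_j$ has a smooth right inverse $P$, and we take
\[
X=P(\kappa\ph_j-\pa_t\ph_j),\qquad\kappa=\tfrac14\dv(P\pa_t\ph_j).
\]
Then $R_j=(\kappa+\frac12\dv X)\ph_j$ near $Z_j$. On $Z_j$ we have $\dv X=\kappa\operatorname{tr}(P\nabla\ph_j)-4\kappa=-2\kappa$, so the scalar factor vanishes there.

By a partition of unity, it is enough to find $S_j$ locally. Near $Z_j$ the map $\ph_j$ is a submersion, so $\kappa+\frac12\dv X=b\cdot\ph_j$ for a smooth vector $b$. We set
\[
S_jy=2(b\cdot y)\ph_j-(b\cdot\ph_j)y .
\]
Where $\ph_j\neq0$ we set $S_jy=(R_j/\overline{\ph_j})\,\overline y$. This quotient is smooth up to $\pa\Om_j(t)$, because $R_j$ vanishes there and $\ph_j$ vanishes exactly to first order. Both choices are trace--free and satisfy \eqref{transport}. Finally we extend $S_j$ to $[0,T]\times\overline\Om$.
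\end{proof}

\section{Convergence to the segregated flow}\label{convergence}

In this section we prove Theorem \ref{conv}. We fix a regular solution $\ph$ on $[0,T]$. Constants may depend on $\ph$ and $T$, but not on $t$, $\beta$ or $\psi$.

Let $d=\operatorname{dist}(\cdot,\Ga(t))$. Choose $r_0>0$ such that $\cC=\{d<r_0\}\subset\subset\Om$ is a tubular neighborhood of $\Ga(t)$ in which $cd\le|\ph|\le Cd$. Let $\tilde\ph_j$ be a smooth function on $[0,T]\times\overline\Om$ which equals $\ph_j$ in $\Om_j$ and vanishes near $\Om_k\setminus\cC$. We have $|\tilde\ph_j|\le C|\ph|$ and, by nondegeneracy,
\begin{equation}\label{level}
|\{|\ph|\le s\}|\le Cs\qquad\text{for every }s>0 .
\end{equation}

\subsection{The distance from a segregated state}

Here and in the next subsection $t$ is fixed and $\psi\in H^1_0(\Om;\C^2)$ is arbitrary. We put
\[
\delta=(K/\beta)^{1/4}
\]
and assume $\delta\le1$. The number $K\ge1$ will be fixed at the end of the proof of Proposition \ref{quad}, and no constant before that point depends on it. Define
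\[
\begin{gathered}
P_j=\{|\psi_j|>2\delta,\ |\psi_k|\le\delta\},\qquad M=\Om\setminus(P_1\cup P_2),\\
W=(P_1\cap\Om_2)\cup(P_2\cap\Om_1).
\end{gathered}
\]
Thus $W$ is the set occupied by the wrong phase. At each point of $M$,
\begin{equation}\label{alt}
\text{either}\quad|\psi_1|,|\psi_2|\le2\delta\qquad\text{or}\quad|\psi_1|,|\psi_2|>\delta .
\end{equation}
We introduce the density
\[
e=\begin{cases}
|\nabla(\psi_j-\tilde\ph_j)|^2+|\nabla\psi_k|^2+d\,\mathbf 1_W&\text{in }P_j,\\
1+|\nabla\psi|^2&\text{in }M,
\end{cases}
\]
and the quantities
\[
D_1=\int_\Om e+I_\beta(\psi),\qquad D_0=\int_\Om|\psi-\ph|^2+\int_W|\ph|,\qquad D=D_0+D_1 .
\]
Displacing the interface by $h$ makes $D$ of order $h^2$, whereas $\|\psi-\ph\|_{H^1}^2$ is of order $h$. This is why we work with $D$.

\begin{lemma}\label{compare}
Let $\sigma=\|\psi-\ph\|^2_{H^1}+I_\beta(\psi)+\delta$. Then
\begin{itemize}
\item[(i)] $|\nabla(\psi-\ph)|^2\le C(e+\mathbf 1_W)$ almost everywhere;
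\item[(ii)] $\|\psi-\ph\|_{H^1}^4\le C(D_0+D^2)$;
\item[(iii)] $D\le C\sigma^{1/3}$ if $\sigma\le1$.
\end{itemize}
\end{lemma}

\begin{proof}
Outside $M\cup W$ we have $e=|\nabla(\psi-\ph)|^2$. On $M\cup W$ the quantities $e+\mathbf 1_W$ and $1+|\nabla(\psi-\ph)|^2$ are comparable. This gives (i).

Next, $|W\setminus\cC|\le CD$. Also $|W\cap\cC|\le C(r+D_0/r)$ for every $r>0$, whence $|W\cap\cC|^2\le CD_0$. Together with (i), this gives (ii).

A point of $(M\cup W)\cap\Om_j$ is not in $P_j$, so there either $|\psi_j|\le2\delta$ or $|\psi_1|,|\psi_2|>\delta$. The second case occurs on a set of measure at most $I_\beta(\psi)/K$. In the first case $|\ph|\le2\delta+|\psi-\ph|$. By \eqref{level}, $|M\cup W|\le C(\sigma+s+\sigma/s^2)$ for every $s>0$. Choosing $s=\sigma^{1/3}$ we obtain (iii).
\end{proof}

The lower order part $D_0$ can be controlled from the region where $\ph$ is not small.

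\begin{lemma}\label{interp}
For every $\vartheta>0$ there exist $s,\kappa,C_\vartheta>0$ such that, if $D\le\kappa$,
\[
D_0\le\vartheta D+C_\vartheta(\delta+Q_s),\qquad
Q_s:=\sum_j\int_{\{|\ph_j|\ge s\}}|\psi_j-\ph_j|^2 .
\]
\end{lemma}

\begin{proof}
Let $0<r<r_0/2$, and let $s$ be so small that $|\ph|\ge s$ on $\{r\le d\le2r\}$.

\textbf{Near the interface.} Parametrize a normal segment by the signed distance $\tau\in(-2r,2r)$, positive in $\Om_1$. On almost every such segment $\psi$ is absolutely continuous. Put
\[
g=\psi_1-\ph_1,\qquad E=\int_{-2r}^{2r}e\,d\tau,\qquad b=\frac1r\int_r^{2r}|g|^2d\tau,
\]
and choose $\tau_0\in(r,2r)$ with $|g(\tau_0)|^2\le b$. The length $m$ of the part of the segment lying in $W$ satisfies $m^2/4\le\int_W|\tau|\,d\tau\le E$. By Lemma \ref{compare}(i), $\sup|g|^2\le C(b+rE+m^2)$, and so
\[
\int_{-r}^r|g|^2d\tau\le Cr(b+E).
\]
Suppose that $P_2$ meets $(0,\tau_0)$, and let $\tau_1$ be the supremum of the intersection. Then $|\psi_1(\tau_1)|\le\delta$, and $(\tau_1,\tau_0)$ does not meet $W$. Hence
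\[
c\tau_1\le|\ph_1(\tau_1)|\le\delta+|g(\tau_1)|\le\delta+\sqrt b+C\sqrt{rE}.
\]
In any case, therefore,
\[
\int_{W\cap(0,r)}|\ph|\,d\tau\le C(\delta^2+b+rE).
\]
We integrate over $\Ga$ and repeat the argument with the components exchanged. The contribution of $\{d<r\}$ to $D_0$ is then at most $CrD+C_r(\delta+Q_s)$.

\textbf{Away from the interface.} In $\Om^r=\{d>r\}$ we have $\mathbf 1_{M\cup W}\le C_re$. By Lemma \ref{compare}(i) and Sobolev's inequality, $\|\psi-\ph\|^2_{L^6(\Om^r)}\le C_rD$. The set $\Sigma=\Om^r\cap(\{|\ph|<s\}\cup M\cup W)$ has measure at most $C_r(s+D)$, so
\[
\int_\Sigma|\psi-\ph|^2\le C_r(s+D)^{2/3}D .
\]
On $(\Om^r\setminus\Sigma)\cap\Om_j$ we have $|\ph_j|\ge s$ and $|\psi_k|\le\delta$. Hence the integral of $|\psi-\ph|^2$ over $\Om^r\setminus\Sigma$ is at most $Q_s+C\delta^2$. On $W\cap\Om^r\cap\Om_j$ we have $|\psi_j|\le\delta$. There, either $|\ph|<s\le(s/r)e$, or
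\[
s\le|\ph|\le\frac{|\ph_j|^2}s\le\frac2s\big(|\psi_j-\ph_j|^2+\delta^2\big).
\]

Altogether,
\[
D_0\le\big(Cr+C_r(s+D)^{2/3}+s/r\big)D+C_{r,s}(\delta+Q_s).
\]
We choose first $r$, and then $s$ and $\kappa$.
\end{proof}

\subsection{Quadratic estimates at a critical state}

We call a functional
\[
\cL_t(\psi)=\sum_j\int_\Om L_j(t,x,\psi_j,\nabla\psi_j)\,dx
\]
\emph{admissible} if $L_j(t,x,z,p)$ is the sum of a real quadratic form in $(z,p)$ and a real quartic form in $z$, with coefficients smooth on $[0,T]\times\overline\Om$. No positivity is required. We usually omit $t$ and $x$. We say that $\ph$ is \emph{critical} for $\cL$ if, for every $t$,
\begin{equation}\label{crit}
\begin{aligned}
\dv\pa_pL_j(\ph_j,\nabla\ph_j)&=\pa_zL_j(\ph_j,\nabla\ph_j)&&\text{in }\Om_j,\\
L_1(0,\nabla\ph_1)&=L_2(0,\nabla\ph_2)&&\text{on }\Ga .
\end{aligned}
\end{equation}

\begin{prop}\label{quad}
Let $\cL$ be admissible and let $\ph$ be critical for $\cL$.
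\begin{itemize}
\item[(i)] If $D\le1$, then $|\cL(\psi)-\cL(\ph)|\le C(D+\delta)$.
\item[(ii)] If $L_j(0,p)=|p|^2$ for $j=1,2$, then $K$ can be chosen so that
\[
\cL(\psi)+I_\beta(\psi)-\cL(\ph)\ge cD_1-C(D_0+D^2+\delta).
\]
\end{itemize}
\end{prop}

\begin{proof}
\textbf{Subtraction of a null Lagrangian.} Evaluating $L_j$ and its derivatives at $(\tilde\ph_j,\nabla\tilde\ph_j)$, define the smooth functions
\[
Y_j=\pa_pL_j,\qquad\rho_j=\pa_zL_j-\dv Y_j,\qquad\ell_j=L_j-\dv(Y_j^{T}\tilde\ph_j).
\]
With $f_j=\psi_j-\tilde\ph_j$, Taylor's formula reads
\begin{multline}\label{taylor}
L_j(\psi_j,\nabla\psi_j)=\ell_j+\dv(Y_j^T\psi_j)+\rho_j\cdot f_j+L_j(0,\nabla f_j)\\
+O\big(|f_j||\nabla f_j|+|f_j|^2+|f_j|^4\big).
\end{multline}
The function $\rho_j$ vanishes in $\Om_j$ and in $\Om_k\setminus\cC$, so $|\rho_j|\le C|\ph|\mathbf 1_{\Om_k}$. By Euler's identity,
\begin{equation}\label{euler}
\ell_j=-L_j(0,\nabla\tilde\ph_j)\quad\text{wherever }\tilde\ph_j=0 .
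\end{equation}
Hence $\ell_1=\ell_2$ on $\Ga$. The function $\ell$, equal to $\ell_j$ in $\Om_j$, is therefore continuous, and
\[
|\ell_j-\ell|\le Cd\,\mathbf 1_{\Om_k},\qquad\int_\Om\ell=\cL(\ph).
\]

Let $\gamma:\C\to\C$ be a map with Lipschitz constant independent of $\delta$, such that $\gamma(z)=0$ for $|z|\le\delta$ and $|\gamma(z)-z|\le2\delta$ for all $z$. Since $\gamma(\psi_j)\in H^1_0$,
\[
\cL(\psi)-\cL(\ph)=\int_\Om\Theta,\qquad
\Theta:=\sum_j\big[L_j(\psi_j,\nabla\psi_j)-\dv(Y_j^T\gamma(\psi_j))\big]-\ell .
\]
Put
\[
e_0=|\psi-\ph|^2+|\psi-\ph|^4+|\ph|\mathbf 1_W+\delta .
\]
By Lemma \ref{compare}(ii) and Sobolev's inequality, $\int e_0\le C(D_0+D^2+\delta)$. Almost everywhere in $P_j$ we have $|f_j|\le|\psi-\ph|+C|\ph|\mathbf 1_W$, while $\gamma(\psi_k)$ and its gradient vanish. So \eqref{taylor} gives, in $P_j$,
\begin{multline}\label{pure}
\Theta=L_j(0,\nabla f_j)+L_k(0,\nabla\psi_k)+Y_j\cdot\nabla(\psi_j-\gamma(\psi_j))\\
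+\ell_j-\ell+O(e_0+\sqrt{ee_0}).
\end{multline}

\textbf{Proof of (i).} Take $\gamma(z)=\eta(|z|/\delta)z$. The third term in \eqref{pure} vanishes, so $|\Theta|\le C(e+e_0)$ in $P_j$. In $M$ we have $|\Theta|\le C(1+|\nabla\psi|^2+|\psi|^4)\le C(e+e_0)$. Integration gives (i).

\textbf{Proof of (ii).} Take $\gamma(z)=(1-2\delta/|z|)^+z$. We claim that
\begin{equation}\label{point}
\Theta+\tfrac12\beta|\psi_1|^2|\psi_2|^2\ge ce-Ce_0\quad\text{almost everywhere},
\end{equation}
which implies (ii). By \eqref{euler} and nondegeneracy, $-\ell>0$ on the zero set of $\ph$ in $\overline\Om$. By compactness,
\begin{equation}\label{ell}
-\ell\ge c-C|\ph|^2\quad\text{in }\Om .
\end{equation}

Consider first $P_j$. There $\nabla(\psi_j-\gamma(\psi_j))=H\nabla\psi_j$, where $H$ is $2\delta/|\psi_j|$ times the orthogonal projection onto $\R\, i\psi_j$. In particular $0\le H\le\mathrm{Id}$. Write $Y_j=2\nabla\psi_j-y$, so that $y=2\nabla f_j+O(|\tilde\ph_j|)$. Completing the square,
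\[
Y_j\cdot H\nabla\psi_j\ge-\tfrac18\,y\cdot Hy
\ge-\tfrac34|\nabla f_j|^2-C\frac{\delta}{|\psi_j|}|\tilde\ph_j|^2 .
\]
Moreover $\delta|\tilde\ph_j|^2/|\psi_j|\le2\delta|\psi_j|+|f_j|^2\le Ce_0$. Next,
\[
\ell_j-\ell\ge cd-C|\ph|\quad\text{in }\Om_k .
\]
In $\cC$ this holds because $d\le C|\ph|$. Outside $\cC$ it follows from $\ell_j=0$ and \eqref{ell}. Inserting these bounds in \eqref{pure} gives \eqref{point} in $P_j$.

In $M$ we use \eqref{alt}. Where $|\psi_1|,|\psi_2|\le2\delta$, the divergence terms vanish almost everywhere and $|\ph|^2\le Ce_0$. By \eqref{ell}, $\Theta\ge\frac12|\nabla\psi|^2+c-Ce_0$ there. Where $|\psi_1|,|\psi_2|>\delta$, we have
\[
\Theta\ge\tfrac12|\nabla\psi|^2-C_1-Ce_0,\qquad\beta|\psi_1|^2|\psi_2|^2\ge K,
\]
with $C_1$ independent of $K$. The choice $K=2C_1+2$ proves \eqref{point}.
\end{proof}

\subsection{The modulated energy}

Let $T_t$ be the frame given by Proposition \ref{freeze}. From now on
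\[
\cL_t(\xi)=\sum_j\int_\Om\Big(|\nabla\xi_j|^2-\frac{\omega_j}2|\xi_j|^4\Big)-(i\cG\xi,\xi).
\]
This functional is admissible, with $L_j(0,p)=|p|^2$. By \eqref{sym} and \eqref{FB}, its Euler--Lagrange expression at $\ph$ in $\Om_j$ is $2i(\pa_t\ph-\cG\ph)_j=0$. The second condition in \eqref{crit} is the pressure law in \eqref{FB}. So $\ph$ is critical for $\cL$, and we fix $K$ according to Proposition \ref{quad}(ii).

Let $\psi$ solve \eqref{GP}, and put
\[
\cF(t)=\cL_t(\psi(t))+I_\beta(\psi(t))-\cL_t(\ph(t)).
\]

\begin{lemma}\label{energy}
The function $\cF$ is of class $C^1$, and $|\cF'|\le C(D+\delta)$ whenever $D\le1$.
\end{lemma}

\begin{proof}
The change of variables $x=\Phi_t(y)$ writes $\cL_t(T_tz)$ as an admissible functional of $z$, with Lagrangians $\hat L_j(t,\cdot)$. Conditions \eqref{crit} are invariant under this operation: the first expresses stationarity under variations supported in $\Om_j$, and both sides of the second are multiplied by $J$. Hence the \emph{fixed} state $\ph(0)$ satisfies \eqref{crit} for $\hat L_j(t,\cdot)$, for every $t$. As \eqref{crit} is linear in the Lagrangians, $\ph(0)$ satisfies it for $\pa_t\hat L_j$ too. Changing variables back, we obtain an admissible functional $\cR$, for which $\ph$ is critical, such that
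\[
\pa_t[\cL_t(T_tz)]=\cR_t(T_tz)\quad\text{for every fixed }z .
\]
In particular $\frac d{dt}\cL_t(\ph(t))=\cR_t(\ph(t))$. Also, from
\[
I_\beta(T_tz)=\beta\int_\Om J^{-1}|B_1z_1|^2|B_2z_2|^2
\]
we get $|\pa_t[I_\beta(T_tz)]|\le CI_\beta(T_tz)$.

Now write $\psi(t)=T_tz(t)$. Then $z$ is continuous in $H^2\cap H^1_0$ and $C^1$ in $L^2$, which justifies the chain rule. By \eqref{GP}, the $L^2$ gradient of $\cL_t+I_\beta$ at $\psi$ is
\[
2i(\pa_t\psi-\cG\psi)=2iT_t\pa_tz,
\]
and this is orthogonal to $T_t\pa_tz$. Thus the variation of $z$ does not contribute to $\cF'$, and
\begin{equation}\label{Fprime}
|\cF'-(\cR_t(\psi)-\cR_t(\ph))|\le CI_\beta(\psi).
\end{equation}
We conclude by applying Proposition \ref{quad}(i) to $\cR$.
\end{proof}

It remains to control $Q_s$. Differentiating a localized $L^2$ distance would produce the term $\beta|\psi_k|^2|\psi_j|$, which $D$ does not bound. We avoid it by ignoring the small values of $\psi_j$. For $s>0$ let
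\[
\theta(z)=\eta(8|z|/s)z,\qquad\chi_j=\eta(2|\ph_j|/s),\qquad
\cB(t)=\sum_j\int_\Om\chi_j|\theta(\psi_j)-\ph_j|^2 .
\]

\begin{lemma}\label{bulk}
We have $Q_s\le9\cB$ and $\cB\le9\|\psi-\ph\|_{L^2}^2$. Moreover $|\cB'|\le C_sD$ whenever $D\le1$.
\end{lemma}

\begin{proof}
On the support of $\chi_j$ we have $|\ph_j|\ge s/2$. There $|\theta(\psi_j)-\ph_j|$ and $|\psi_j-\ph_j|$ coincide if $|\psi_j|\ge s/4$. Otherwise both lie between $|\ph_j|/2$ and $3|\ph_j|/2$. This proves the first two inequalities.

Write the $j$-th integrand as $G(t,x,g)$, with $g=\psi_j-\ph_j$. The function $G-\chi_j|g|^2$ is smooth and is supported in $\{s/4\le|g|\le C_s\}$. Therefore
\[
|\pa_tG|\le C_s|g|^2,\qquad|\pa_gG|+|\nabla_x\pa_gG|\le C_s|g|,\qquad|\pa_g^2G|\le C_s .
\]
Furthermore $\pa_gG=0$ when $|\psi_j|\le s/8$, so $|\pa_gG|\le C_s|\psi_j|$. In $\Om_j(t)$ we have
\[
\pa_tg=i\Delta g+i\omega_j(|\psi_j|^2\psi_j-|\ph_j|^2\ph_j)-i\beta|\psi_k|^2\psi_j .
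\]
After one integration by parts,
\[
\Big|\frac d{dt}\int_\Om G\Big|\le C_s\int_{\operatorname{supp}\chi_j}\big(|\nabla g|^2+|g|^2+|g|^4\big)+C_sI_\beta(\psi).
\]
On the support of $\chi_j$ we have $d\ge cs$, hence $\mathbf 1_W\le C_se$. The claim follows from Lemma \ref{compare}(i) and (ii).
\end{proof}

\subsection{Proof of the convergence theorem}

\begin{proof}[Proof of Theorem \ref{conv}]
Proposition \ref{quad}(ii) gives $\cF\ge cD-C(D_0+D^2+\delta)$. We apply Lemma \ref{interp} with $\vartheta=c/(4C)$; this fixes $s$. By Lemma \ref{bulk}, there are $\kappa\in(0,1]$ and $C_2,c_2>0$ such that
\[
\cY:=\cF+C_2(\cB+\delta)\ge c_2(D+\delta)\quad\text{whenever }D\le\kappa .
\]
By Lemmas \ref{energy} and \ref{bulk}, $\cY'\le C\cY$ whenever $D\le\kappa$. Since $\cL_0$ is Lipschitz on bounded subsets of $H^1_0$, we also have $\cY(0)\le C\ep$.

The function $\sigma(t)$ of Lemma \ref{compare} is continuous, and there is $\sigma_0>0$ such that $\sigma\le\sigma_0$ implies $D\le\kappa$. If $\ep_0$ is small, then $\delta\le1$ and $\sigma(0)<\sigma_0$. On any interval $[0,t_1]$ on which $\sigma\le\sigma_0$, Gronwall's lemma gives $D+\delta\le C\ep$. By Lemma \ref{compare}(ii) we then have $\sigma\le C\ep^{1/2}<\sigma_0/2$ on that interval, after reducing $\ep_0$. By continuity, $D\le C\ep$ on all of $[0,T]\cap[0,T_\beta)$, and \eqref{main} follows.

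Finally, for fixed $\beta$, an $H^2$ solution cannot blow up while its $H^1$ norm stays bounded, if $N\le2$ or if $\Om$ is the torus. This is the standard continuation criterion, which follows from the logarithmic inequality of \cite{bg} in the first case and from the trilinear estimates of \cite{bou} in the second. Since \eqref{main} bounds the $H^1$ norm, $T_\beta>T$.
\end{proof}

\section{Solvability of the limiting problem}\label{limit}

We now prove Theorem \ref{exist}. Throughout this section $\ph^0$ is a nondegenerate state, and $\Ga,\Om_1,\Om_2$ are its interface and phases. Near $\Ga$, let $\tau$ be the signed distance, $n=\nabla\tau$, and $\pi$ the projection onto $\Ga$. We put $m_j=\pa_n\ph_j^0|_\Ga$. A smooth function of $(t,y)$ is \emph{flat} if it vanishes to infinite order at $t=0$.

\subsection{A linear transmission problem}

Consider the real Hilbert space $V$ of pairs $z\in H^1(\Om_1;\C)\times H^1(\Om_2;\C)$ which vanish on $\pa\Om$ and satisfy
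\[
z_1/m_1=z_2/m_2\in\R\quad\text{on }\Ga .
\]
Given smooth real matrices $A_j$ and vectors $G_j$ on $[0,T_0]\times\overline\Om_j$, let
\[
a(t;z,\zeta)=\sum_j\int_{\Om_j}A_j(z_j,\nabla z_j)\cdot(\zeta_j,\nabla\zeta_j),\qquad
\langle G,\zeta\rangle=\sum_j\int_{\Om_j}G_j\cdot(\zeta_j,\nabla\zeta_j).
\]
We write $|\cdot|_l$ for the $C^l$ norm in $(t,y)$, taken on each side of $\Ga$.

\begin{prop}\label{linear}
Suppose that $a$ is symmetric on $V$ and that $A_j(0,p)\cdot(0,p)\ge c_0|p|^2$, with $c_0>0$. For every flat $G$ there is a unique flat $z$, with $z(t)\in V$, such that
\begin{equation}\label{weak}
(i\pa_tz,\zeta)=a(t;z,\zeta)+\langle G,\zeta\rangle\qquad\text{for all }\zeta\in V,\ t\in[0,T_0].
\end{equation}
For every $l\ge0$,
\[
|z|_l\le C_l\big(|G|_{l+2}+|A|_{l+2}|G|_1\big),
\]
where $C_l$ depends on $A$ only through $c_0$ and a bound for $|A|_1$.
\end{prop}

\begin{proof}
Put $\mu_l=|G|_l+|A|_l|G|_1$. The interpolation inequalities for $C^l$ norms give
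\begin{equation}\label{tame}
|A|_p\,\mu_q\le C\mu_{p+q-1}\qquad(p,q\ge1).
\end{equation}

\textbf{Energy estimate.} The embedding $V\subset L^2$ is compact, and test functions are dense in $L^2$. Hence there is a finite dimensional \emph{complex} subspace $E\subset C_c^\infty(\Om_1)\times C_c^\infty(\Om_2)$, with $L^2$ projection $\Pi$, such that
\[
a(t;z,z)+C_0\|\Pi z\|_{L^2}^2\ge c\|z\|_V^2 .
\]
Let $V_q\supset E$ be increasing finite dimensional real subspaces of $V$ with dense union. We solve \eqref{weak} in $V_q$, with $z(0)=0$ and with $i$ replaced by $i-1/q$. This is a nonsingular linear system of ordinary differential equations, because $((i-1/q)\zeta,\zeta)=-\|\zeta\|^2_{L^2}/q$. Its solution is flat.

Testing with $\pa_tz$ gives $a(t;z,\pa_tz)+\langle G,\pa_tz\rangle\le0$. Testing with $\zeta\in E$ gives $\|\Pi\pa_tz\|_{L^2}\le C(\|z\|_V+\|G\|_{V^*})$, since $\Pi$ commutes with $i$. By the symmetry of $a$,
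\[
\frac d{dt}\Big[a(t;z,z)+2\langle G,z\rangle+C_0\|\Pi z\|_{L^2}^2\Big]
\le C\big(\|z\|_V^2+\|G\|^2_{V^*}+\|\pa_tG\|_{V^*}^2\big).
\]
As $G(0)=0$, Gronwall's lemma yields
\begin{equation}\label{basic}
\|z(t)\|_V^2\le C\int_0^t\|\pa_tG\|_{V^*}^2 ,
\end{equation}
uniformly in $q$. The same computation applies to solutions of \eqref{weak} and proves uniqueness.

\textbf{Time derivatives.} We differentiate the equation $k$ times and apply \eqref{basic}. This gives
\[
\|\pa_t^kz(t)\|_V^2\le C_k\int_0^t\Big(|G|_{k+1}+\sum_{p=1}^{k+1}|A|_p\|\pa_t^{k+1-p}z\|_V\Big)^2 .
\]
The term $p=1$ is absorbed by Gronwall's lemma. By induction and \eqref{tame},
\begin{equation}\label{time}
\sup_t\|\pa_t^kz\|_V\le C_k\mu_{k+1}.
\end{equation}
Letting $q\to\infty$, we obtain a solution $z\in C^\infty([0,T_0];V)$ of \eqref{weak} which satisfies \eqref{time} and whose time derivatives all vanish at $t=0$.

\textbf{Space derivatives.} Suppose that $w\in V$ satisfies $a(t;w,\zeta)=(f,\zeta)+\langle F,\zeta\rangle$ for all $\zeta\in V$. Then, for $m\ge1$ and with norms taken on each side of $\Ga$,
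\begin{equation}\label{elliptic}
\|w\|_{H^{m+1}}\le C_m\Big(\|f\|_{H^{m-1}}+\|F\|_{H^m}+\sum_{p=1}^m|A|_p\|w\|_{H^{m+1-p}}\Big).
\end{equation}
This follows from the usual difference quotient argument. Indeed, after dividing $w_j$ by $m_j\circ\pi$ and flattening $\Ga$, the constraint becomes $w_1=w_2\in\R$, which is invariant under tangential translations and real cutoffs. Coercivity of the principal part then controls the tangential derivatives. The normal derivatives are recovered from the equations on each side, and the sum in \eqref{elliptic} collects the terms from Leibniz' rule.

Let $U_l=\sup_t\max_{k+m\le l}\|\pa_t^kz\|_{H^{m+1}}$. We claim that $U_l\le C_l\mu_{l+1}$. The terms with $m=0$ are covered by \eqref{time}. For $k+m=l$ and $m\ge1$, apply \eqref{elliptic} to $w=\pa_t^kz$, with $f=i\pa_t^{k+1}z$. The norm $\|f\|_{H^{m-1}}$ is at most $U_{l-1}$ if $m\ge2$, and at most $C\mu_{l+1}$ if $m=1$. Thus
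\[
U_l\le C_l\Big(\mu_{l+1}+\sum_{p=1}^l|A|_pU_{l-p}\Big),
\]
and the claim follows by induction from \eqref{tame}. Finally $|z|_l\le CU_{l+1}$, because $N\le3$.
\end{proof}

\subsection{Existence}

We use the terminology of \cite{ham} and two results from that paper. First, if a smooth tame family of linear maps is invertible and the family of inverses is continuous and tame, then the latter is smooth tame (Theorem II.3.1.1). The second result is the implicit function theorem with quadratic error.

\begin{teo}[{\cite[Theorem III.3.3.1]{ham}}]\label{NM}
Let $\cA(F,u)$ be a smooth tame map between tame Fr\'echet spaces, defined near $(F^a,u^a)$, with $\cA(F^a,u^a)=0$. Suppose that there are smooth tame maps $\mathcal V(F,u)g$, linear in $g$, and $\mathcal Q(F,u)\{g',g\}$, bilinear in $g',g$, such that
\[
D_u\cA(F,u)\,\mathcal V(F,u)g=g+\mathcal Q(F,u)\{\cA(F,u),g\}.
\]
Then for every $F$ near $F^a$ there is $u$ near $u^a$ with $\cA(F,u)=0$.
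\end{teo}

\begin{proof}[Proof of Theorem \ref{exist}(i)]
\textbf{Reduction to fixed domains.} Let $0\le\chi\le1$ be a function of $\tau$, supported in a tubular neighborhood of $\Ga$ and equal to $1$ near $\Ga$. For a small real function $h$ on $[0,T_0]\times\Ga$ with $h(0)=0$, put
\[
\Phi_t(y)=y+\chi(y)h(t,\pi(y))n(y).
\]
The unknown is $u=(h,f_1,f_2)$, where $f_j=\ph_j\circ\Phi$ is defined on $[0,T_0]\times\overline\Om_j$ and vanishes on $\pa\Om_j$. Let $\ph^0$ be compatible. For small $T_0$, the family in the definition of compatibility corresponds to some $u^a$, and $\operatorname{Re}(\pa_nf_j^a/m_j)>0$ on $[0,T_0]\times\Ga$. We let $u$ vary near $u^a$, with $u-u^a$ flat.

The parameter is a flat triple $F=(F_0,F_1,F_2)$, where $F_0$ is real and defined on $[0,T_0]\times\Ga$, while $F_1,F_2$ are defined on all of $[0,T_0]\times\overline\Om$. Set
\begin{align*}
\cA_0(F,u)&=(|\nabla\ph_1|^2-|\nabla\ph_2|^2)\circ\Phi-F_0&&\text{on }[0,T_0]\times\Ga,\\
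\cA_j(F,u)&=(i\pa_t\ph_j+\Delta\ph_j+\omega_j|\ph_j|^2\ph_j-F_j)\circ\Phi&&\text{on }[0,T_0]\times\overline\Om_j .
\end{align*}
By compatibility $\cA$ takes flat values. Extending the residuals of $u^a$, we find a flat $F^a$ with $\cA(F^a,u^a)=0$.

The spaces involved, graded by the $C^l$ norms, are tame: Seeley's extension operator \cite{see} and a lifting of boundary values exhibit them as tame direct summands of spaces of smooth functions on closed manifolds. The map $\cA$ is built from nonlinear differential operators, traces and compositions, so it is smooth tame \cite[II.2]{ham}.

\textbf{Linearization.} For a variation $\dot u=(\dot h,\dot f_1,\dot f_2)$, define $\xi_j$ on $\Om_j(t)=\Phi_t(\Om_j)$ by
\[
\xi_j\circ\Phi=\dot f_j-\chi\,(\dot h\circ\pi)\,n\cdot(\nabla\ph_j\circ\Phi).
\]
Let $\nu$ be the unit normal to $\Ga(t)$ pointing into $\Om_1(t)$. The condition $\dot f_j=0$ on $\pa\Om_j$ becomes
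\begin{equation}\label{tangent}
\xi_j=0\ \text{ on }\pa\Om,\qquad\xi_j=-v_\xi\,\pa_\nu\ph_j\ \text{ on }\Ga(t),
\end{equation}
with the same real function $v_\xi=\dot h\,n\cdot\nu$ for $j=1,2$. Conversely, any flat pair $\xi$ of this form determines a unique $\dot u$. Differentiation gives
\begin{equation}\label{error}
\begin{aligned}
D_u\cA_0\,\dot u&=g_0\circ\Phi,\\
D_u\cA_j\,\dot u&=g_j\circ\Phi+\chi\,(\dot h\circ\pi)\,\big((D\Phi)^{-1}n\big)\cdot\nabla\cA_j(F,u),
\end{aligned}
\end{equation}
where
\begin{equation}\label{lin}
\begin{aligned}
g_j&=i\pa_t\xi_j+\Delta\xi_j+K_j\xi_j&&\text{in }\Om_j(t),\\
g_0&=2\pa_\nu\ph_1\cdot\pa_\nu\xi_1-2\pa_\nu\ph_2\cdot\pa_\nu\xi_2+b\,v_\xi&&\text{on }\Ga(t).
\end{aligned}
\end{equation}
Here $K_jy=\omega_j(|\ph_j|^2y+2(\ph_j\cdot y)\ph_j)$ is symmetric, and $b=(n\cdot\nu)^{-1}\pa_n(|\nabla\ph_1|^2-|\nabla\ph_2|^2)$. Let $\Lambda(u)$ denote the map $\dot u\mapsto(g_0,g_1,g_2)\circ\Phi$.

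\textbf{Inversion of $\Lambda(u)$.} By Green's formula, \eqref{lin} is equivalent to the validity of
\begin{multline}\label{green}
(i\pa_t\xi,\zeta)=\sum_j\int_{\Om_j(t)}\big(\nabla\xi_j\cdot\nabla\zeta_j-K_j\xi_j\cdot\zeta_j+g_j\cdot\zeta_j\big)\\
+\frac12\int_{\Ga(t)}(b\,v_\xi-g_0)\,v_\zeta
\end{multline}
for every $\zeta$ of the form \eqref{tangent}. The part of the right hand side which is bilinear in $\xi,\zeta$ is symmetric.

We complete $\Phi$ to a frame. Near $\Ga$ write
\[
\alpha_j+i\alpha_j'=1+\chi\,(\pa_nf_j/m_j-1)\circ\pi,\qquad\alpha_j>0,
\]
and let $B_j$ have the matrix
$\left(\begin{smallmatrix}\alpha_j&0\\ \alpha_j'&1/\alpha_j\end{smallmatrix}\right)$
in the basis $(m_j\circ\pi,\ im_j\circ\pi)$. Elsewhere let $B_j=\mathrm{Id}$. On $\Ga$ we have
\[
B_jm_j=\pa_nf_j=\big((n\cdot\nu)\,\pa_\nu\ph_j\big)\circ\Phi .
\]
Hence $T_t$ maps the fixed space $V$ onto the space of $H^1$ pairs satisfying \eqref{tangent}. For $\xi=T_tz$ and $\zeta=T_t\hat\zeta$, Lemma \ref{ident} gives
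\[
(i\pa_t\xi,\zeta)=(i\pa_tz,\hat\zeta)+(i\cG\xi,\zeta).
\]
The last form is symmetric. Indeed, $\xi_j$ and $\zeta_j$ are real multiples of the same vector on $\Ga(t)$, so $i\xi_j\cdot\zeta_j=0$ there and \eqref{sym} produces no boundary term.

We now pull back by $\Phi$, and use the divergence theorem in $\Om_1$ to write the integrals over $\Ga$ as volume integrals. Then \eqref{green} takes the form \eqref{weak}. The form $a$ is symmetric on $V$, and its principal part $|B_j\nabla z_j(D\Phi)^{-1}|^2$ is positive definite. The coefficients $A$ and $G$ depend tamely on $u$ and $g\circ\Phi$, and $\dot u$ depends tamely on $u$ and $z$. By Proposition \ref{linear}, $\Lambda(u)$ has a tame inverse $\mathcal V(u)$. This inverse is continuous by the tame estimates and the identity
\[
\mathcal V(u')-\mathcal V(u)=\mathcal V(u')\big(\Lambda(u)-\Lambda(u')\big)\mathcal V(u).
\]
Hence it is smooth tame.

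\textbf{Conclusion.} The last term in \eqref{error} is bilinear in $\dot h$ and $\cA(F,u)$, so Theorem \ref{NM} applies. Since $F^a$ is flat, $\eta(t/T)F^a\to F^a$ in $C^\infty$ as $T\to0$. For small $T$ we obtain $u$ with $\cA(\eta(t/T)F^a,u)=0$. The corresponding $\ph$ solves \eqref{FB} on $[0,T]$ and has initial value $\ph^0$. It is nondegenerate after reducing $T$.
\end{proof}

\subsection{Uniqueness and density of the data}

\begin{proof}[Proof of Theorem \ref{exist}(ii)]
Let $\ph,\psi$ be regular solutions with the same initial value. We apply Section \ref{convergence} to them, with an arbitrary large $\beta$; note that $I_\beta(\psi)=0$. System \eqref{GP} was used only in Lemmas \ref{energy} and \ref{bulk}. The proof of Lemma \ref{bulk} needs the equation only where $|\psi_j|\ge s/8$, and there it holds.

For Lemma \ref{energy}, write $\psi(t)=T_tz(t)$. We must check that $t'\mapsto\cL_t(T_tz(t'))$ has zero derivative at $t'=t$. At that time the smooth family $T_tz(t')$ has derivative $\xi=\pa_t\psi-\cG\psi$ inside each phase. Let $v$ be the normal velocity of its interface $\Ga'$, in the direction of the first phase. Then $\xi_j=-v\,\pa_\nu\psi_j$ on $\Ga'$, and the transport theorem and Green's formula show that the derivative equals
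\[
2(i\xi,\xi)+\int_{\Ga'}v\,\big(|\nabla\psi_1|^2-|\nabla\psi_2|^2\big)=0 .
\]
So \eqref{Fprime} holds, and \eqref{main} follows with $\ep=\beta^{-1/4}$. Letting $\beta\to+\infty$ gives $\psi=\ph$.
\end{proof}

\begin{lemma}\label{compat}
Let $\ph$ be a nondegenerate state with $|\nabla\ph_1|=|\nabla\ph_2|$ on its interface. Then $\ph$ is a limit, in $C^1(\overline\Om_1)\times C^1(\overline\Om_2)$, of compatible states with the same interface and the same gradients on it.
\end{lemma}

\begin{proof}
Let $\rho$ be the distance from $\pa\Om_j$. This boundary is noncharacteristic. Hence the Schr\"odinger equation in \eqref{FB} has a formal solution $\sum_{m\ge1}c_m\rho^m$, with $c_m$ smooth on $[0,1]\times\pa\Om_j$ and with $c_1=\pa_\rho\ph_j$ independent of $t$. By Borel's lemma, this series is the Taylor expansion of a smooth function $w_j(t,x)$. Put
\[
\ph_j^r=\ph_j+(1-\eta(\rho/r))\,(w_j(0,\cdot)-\ph_j).
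\]
As $w_j(0,\cdot)-\ph_j=O(\rho^2)$, we have $\ph_j^r\to\ph_j$ in $C^1(\overline\Om_j)$ as $r\to0$, and $\ph^r$ is nondegenerate for small $r$.

Let $u_{j,l}$ be the $l$-th time derivative at $t=0$, computed formally from the equation and the datum $\ph_j^r$. By induction, $u_{j,l}-\pa_t^lw_j(0,\cdot)$ vanishes to infinite order on $\pa\Om_j$. Thus, for $l\ge1$, both $u_{j,l}$ and $\nabla u_{j,l}$ vanish on $\pa\Om_j$. If $t_l\to0$ fast enough, the sums
\[
\ph_j^r+\sum_{l\ge1}(1-\eta(t/t_l))\frac{t^l}{l!}\,u_{j,l}
\]
define, for small $t$, a smooth family of nondegenerate states. This family satisfies the boundary conditions in \eqref{FB} exactly, and the equations to infinite order at $t=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}(iii)]
Let $\ph\in H^1_0$ be segregated, with nontrivial components. By truncation we may suppose it bounded. Put
\[
w=|\ph_1|-|\ph_2|,\qquad q_j=(1-r/|\ph_j|)^+\,\ph_j/|\ph_j| .
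\]
These functions belong to $H^1_0\cap L^\infty$, and $(w^+q_1,w^-q_2)\to\ph$ in $H^1$ as $r\to0$. Such pairs depend continuously on $(w,q_1,q_2)$ under uniformly bounded $H^1$ convergence. So it suffices to approximate a pair $(w^+q_1,w^-q_2)$ in which $w,q_j\in C_c^\infty(\Om)$ and $w$ changes sign. We make three small modifications.

First, let $\rho$ be smooth, positive in $\Om$, and vanishing exactly to first order on $\pa\Om$. We replace $w$ by $w-\kappa\rho$, where $\kappa\neq0$ is a small regular value of $w/\rho$. Now $\nabla w\ne0$ on the zero set of $w$ in $\overline\Om$, and $\Ga=\{w=0\}\cap\Om$ is compact. Second, with a cutoff we make $q_1=q_2=1$ in an $r$--neighborhood of $\Ga\cup\pa\Om$. This changes the pair by $O(r^{1/2})$ in $H^1$. Third, we subtract from $q_1$ and $q_2$ a small common regular value, given by Sard's theorem.

The resulting pair is a nondegenerate state whose two gradients have the same modulus on $\Ga$, and Lemma \ref{compat} applies.
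\end{proof}

\begin{rem}\label{example}
The limit of \eqref{GP} does not define a flow on the whole segregated energy space. Let $\Om=\R/2\pi\Z$ and $\omega_1=\omega_2=0$. Divide the circle into two arcs of lengths $L_1,L_2$. On the $j$-th arc, with $x$ measured from an endpoint, put
\[
\ph_j=\frac{L_j}\pi\sin\Big(\frac{\pi x}{L_j}\Big)e^{-i\pi^2t/L_j^2}.
\]
This is a regular solution for all times. Let $L_2\to0$, and apply Theorem \ref{conv} on $[0,1]$ with $\beta\to+\infty$ fast enough. We obtain solutions of \eqref{GP}, with $I_\beta\to0$, which converge in $C([0,1];H^1)$ to
\[
\big(2|\sin(x/2)|\,e^{-it/4},\ 0\big).
\]
The second component disappears, but it still acts as a wall. On the other hand, solutions with $\psi_2\equiv0$ and the same limiting datum converge to the free evolution of $2|\sin(x/2)|$. The two limits differ, because the free evolution preserves the mean value.
\end{rem}

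\end{document}
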